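\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ann}{\Phi_{\rm ann}}

\title{Infinite Replica Symmetry Breaking in the\\ Three-State Potts Glass on Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-state anti-ferromagnetic Potts model on Erd\H{o}s--R\'enyi graphs just inside its glass phase. This phase was expected to be described by one step of replica symmetry breaking. We prove that no finite number of steps is exact when the average degree at the transition is smaller than $126+16\sqrt{62}\simeq 251.98$: every additional step strictly improves the M\'ezard--Parisi bound. The result includes proper 3-colorings at average degree slightly above 4, so it disproves the conjectured one-step stability of the colorable phase for three colors. We also show that the last Parisi parameter of an optimal color-symmetric solution tends to $1/2$ at the transition.
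\end{abstract}

The cavity method \cite{MP} describes a spin glass on a sparse random graph by a hierarchy of approximations with $k=0,1,2,\dots$ steps of replica symmetry breaking (RSB). Krz\k{a}ka{\l}a and Zdeborov\'a \cite{KZ} applied it to the anti-ferromagnetic Potts model. For three colors they found a continuous glass transition. Their numerical results suggested that it leads to a stable 1RSB phase, as in the fully connected Potts glass \cite{GKS}. They also argued that the whole glass phase is 1RSB at colorable connectivities, although they could not exclude an instability of type I. The stability conditions of \cite{KPW} concern the energetic limit. The instability noted in \cite{ZK} concerns the Parisi parameter $m=1$. Neither addresses the equilibrium solution just beyond the transition.

Two parts of this picture have since become theorems. The location of the three-color transition follows from the condensation formula of \cite{CKPZ} and the reconstruction threshold of \cite{OAI}, which extends the large-degree results of \cite{Sly,MSS}. The free energy is the infimum of the $k$-step bounds \cite{FL,CDGS}, as Panchenko recently proved \cite{Pan}. These results leave open how many steps are needed.

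In this paper we show that infinitely many are needed just beyond the transition, whenever it occurs at an average degree in $[4,c_*)$, with $c_*=126+16\sqrt{62}$. The proof is uniform in $k$, assumes no color symmetry, and covers zero temperature. We first show that optimal solutions have small fields. We then split their last level in two, and reduce the gain to one explicit fourth-order coefficient.

The closest earlier work is Goldschmidt's non-rigorous expansion for a random-bond Potts glass on the Bethe lattice \cite{Gold} (see the account in \cite{CPR}). It predicted a continuous order parameter for three states at low connectivity. Our moment expansions are in the spirit of \cite{Sly,RSZ}. Perturbing the last level to exclude all finite $k$ is the strategy used for the Sherrington--Kirkpatrick ground state in \cite{ACZ}.

\section{The three-state anti-ferromagnet}

Let $\mathcal Z_N$ be the partition function of $\mathcal H=\sum_{(i,j)}\delta(\sigma_i,\sigma_j)$ on $G(N,c/N)$, with three colors and $\beta=1/T\in(0,\infty]$. Put
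\[
\theta=\frac{1-e^{-\beta}}{2+e^{-\beta}}\in(0,\tfrac12],\qquad \lambda=-\theta,\qquad r=c\theta^2,\qquad
\ann=\log3+\frac c2\log\frac{2+e^{-\beta}}3 .
\]
The line $r=1$ is $T_{\rm local}=-1/\log\big(1-3/(\sqrt c+1)\big)$. It ends at $c=4$, $T=0$, where $\theta=1/2$.

We identify the colors with the cube roots of unity, and write $\av{\cdot}$ for the uniform average over spins. A distribution on colors has density $1+2\re z\bar\sigma$, where its mean $z$ lies in the triangle $D$ spanned by the colors. It sends $f_z(\sigma)=1+2\lambda\re z\bar\sigma$ along an edge. The site weight, the outgoing message and the edge weight are
\[
Z_d=\Big\langle\prod_{i=1}^d f_{z_i}\Big\rangle,\qquad
B=\frac1{Z_d}\Big\langle\sigma\prod_{i=1}^d f_{z_i}\Big\rangle,\qquad
Z_e(z,z')=1+2\lambda\re z\bar z' .
\]
Adding an input $z_0$ multiplies $Z_d$ by $Z_e(z_0,B)$. To control hard fields we use the convex function
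\[
Y(z)=1/\min_\sigma(1-\re z\bar\sigma)\ge1,\qquad\text{for which}\qquad 1/Y(z)\le f_z\le 3/2 .
\]
Throughout, $d$ is Poisson with mean $c$.

We use the following two results.
\begin{itemize}
\item[(A)] \cite[Theorem 1.1]{OAI}. For the three-state symmetric channel with eigenvalue $\lambda\in[-1/2,1]$ on a Poisson($c$) tree, there is no reconstruction when $c\lambda^2\le1$, equality included. That is, the mean of the root spin given generation $n$ tends to zero in $L^2$.
\item[(B)] \cite{AM}. For $c\le4.03$, $G(N,c/N)$ is 3-colorable with high probability.
\end{itemize}

\section{The cavity method with $k$ steps}

\subsection{Trials}

A $k$-step \emph{trial} consists of parameters $0=m_0\le m_1\le\dots\le m_k\le1$ and a message $z(\omega_0,\dots,\omega_k)\in D$, where the $\omega_j$ are independent random variables. Let $Z$ be a function of independent copies of $z$, called inputs. Define
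\[
X_k=\log Z,\qquad X_{j-1}=\frac1{m_j}\log\E_je^{m_jX_j},\qquad [Z]=\E X_0 .
\]
Here $\E_j$ integrates the variables $\omega_j$ of all inputs, and $X_{j-1}=\E_jX_j$ if $m_j=0$. Only the nested conditional law $\pi$ of $z$ matters. It ranges over the compact convex set obtained from $D$ by taking probability measures $k+1$ times. Let $\cE(\pi,\pi')=[Z_e]$ for inputs of laws $\pi,\pi'$, and set
\[
V(c)=\E_d[Z_d],\qquad F=V(c)-\frac c2\,\cE(\pi,\pi),\qquad \Phi_k=\ann+\inf_{k\text{-step trials}}F .
\]
At $\beta=\infty$ we admit all trials with finite $\cE(\pi,\pi)$. Thus $\Phi_0$ is the best replica symmetric value, and $\Phi_1$ is the best 1RSB value with site-dependent surveys. The trial $z=0$ has $F=0$. For $\beta<\infty$,
\begin{equation}\label{MPformula}
\Phi:=\lim_{N\to\infty}N^{-1}\E\log\mathcal Z_N=\inf_k\Phi_k .
\end{equation}
The upper bound is the interpolation of \cite{FL,CDGS}, and equality is \cite[Theorem 2.4]{Pan}. Our proofs use only the upper bound.

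A trial is \emph{color-symmetric} if $\pi$ is invariant under permutations of the colors. This is the class produced by the random permutations used in \cite{KZ}. Everything below also holds with the infimum restricted to this class.

For $\beta<\infty$ the infimum is attained, by compactness. Without changing $F$ we may merge levels with equal parameters, replace $z$ by $\E_kz$ if $m_k=1$, and drop a last level on which $z$ does not depend. The trial is then \emph{reduced}: either $k=0$, or
\[
0<m_1<\dots<m_k<1,\qquad \Delta:=\E|\xi|^2>0,\qquad \xi:=z-\E_kz .
\]

\subsection{The cavity equation}

The \emph{tilt} by $Z$ gives the variables of level $j\ge1$ the conditional density $e^{m_j(X_j-X_{j-1})}$. Let $\cT\pi$ be the nested law of $B$ under the tilt by $Z_d$, with $d$ included in level $0$. By backward induction on $j$, $[ZZ']-[Z]$ is the value of $[Z']$ under the tilt by $Z$. Hence adding an input of law $\pi'$ increases $V$ by $\cE(\pi',\cT\pi)$. The derivative of $F$ along a signed measure $\dot\pi$ of mass zero is therefore
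\begin{equation}\label{variation}
c\,\cE(\dot\pi,\cT\pi-\pi).
\end{equation}

We also use the representation by a Ruelle cascade with weights $v_\alpha$ \cite[Chapters 2 and 4]{Book}. Each input carries an independent copy of $\omega_j$ at every node of depth $j$. With $\overline Z=\sum_\alpha v_\alpha Z_\alpha$ one has $[Z]=\E\log\overline Z$. If $\alpha$ is sampled from $v$, the tilt is the law of the variables along $\alpha$ under the density
\[
W=Z_\alpha/\overline Z .
\]

\begin{lemma}\label{fixed}
A reduced minimizer satisfies $\cT\pi=\pi$. At $\beta=\infty$ this holds provided $Y(z)$ has all moments.
\end{lemma}
\begin{proof}
View $z$ as a vector in $\mathbb R^2$. Sample $\alpha_1,\dots,\alpha_n$ from $v$, and let $\Theta_n(\pi)$ be the conditional mean of $z_{\alpha_1}\otimes\dots\otimes z_{\alpha_n}$ given these indices. Expanding the logarithm gives
\[
\cE(\pi,\pi')=-\sum_{n\ge1}\frac{(2\theta)^n}{n}\,\E\,\Theta_n(\pi)\cdot\Theta_n(\pi').
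\]
The derivative \eqref{variation} in the direction $\cT\pi-\pi$ is non-negative at a minimizer. Hence $\Theta_n(\cT\pi)=\Theta_n(\pi)$ almost surely, for all $n$. Every finite branching pattern has positive probability, so the two arrays have the same moments and thus the same nested law. At $\beta=\infty$, the moments of $Y$ make all terms finite.
\end{proof}

\section{Optimal trials near the transition}

Fix $c_0\ge4$ and $\theta_0=c_0^{-1/2}$. Consider any sequence $(c,\theta)\to(c_0,\theta_0)$ with $r>1$. For each term choose any $k$ and a reduced minimizer, whose depth we still call $k$. Limits and estimates refer to such a sequence and hold for all its late terms. Constants do not depend on $k$ or $\beta$. We assume $\beta<\infty$ until zero temperature is added in Section~\ref{zero}.

\subsection{The liquid phase}

We first show that the liquid phase survives a small perturbation. Add to the model a Poisson($\delta N$) number of factors
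\[
1+\tfrac12\,g_1(\sigma_{i_1})g_2(\sigma_{i_2})g_3(\sigma_{i_3})g_4(\sigma_{i_4})
\]
on uniformly random quadruples of sites. The $g_j$ are independent uniform bijections from the colors to $\{-1,0,1\}$. Let $Z_4$ be the average of such a factor under four messages.

\begin{lemma}\label{liquid}
There is $\delta_0>0$ such that the enlarged model has $\lim N^{-1}\E\log\mathcal Z_N=\ann$ whenever $\theta_0/2\le\theta<1/2$, $c\theta^2\le1$ and $\delta\le\delta_0$.
\end{lemma}
\begin{proof}
Regard an edge as a factor of arity four which ignores two arguments. We check the hypotheses of \cite[Section 2]{CKPZ}. The normalized factors take values in $(0,2)$ and have uniform marginals (SYM). Their mean weights under a product measure, $1-2\theta|z|^2$ and $1$, are concave and maximal at $z=0$ (BAL). Condition POS reduces to $(x-y)^2\ge0$ and $x^4-4xy^3+3y^4\ge0$.

Under these hypotheses the quenched and annealed limits agree below the first density at which
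\[
\mathcal B(\nu)=\E\Lambda(Z_{\rm site})-\frac c2\,\E\Lambda(Z_e)-3\delta\,\E\Lambda(Z_4),\qquad\Lambda(x)=x\log x,
\]
is positive for some message law $\nu$ of mean zero. By continuity they also agree at that density. Here $Z_{\rm site}$ involves Poisson($c$) edges and Poisson($4\delta$) new factors. So it suffices to prove $\sup\mathcal B=0$ in the stated range.

Let $\mathcal S\nu$ be the law of the outgoing message under the weight $Z_{\rm site}$. Use $\Lambda(1-y)=-y+\sum_{n\ge2}y^n/(n(n-1))$. As in Lemma~\ref{fixed}, the derivative of $\mathcal B$ towards $\mathcal S\nu$ is a sum of squares, and it is positive unless $\mathcal S\nu=\nu$. A maximizer is therefore a fixed point.

A fixed point is the law of the root posterior given a noisy observation of generation $n$, for every $n$. So its second moment is at most that of the limit $\nu_*$ obtained from exact observations. The law $\nu_*$ is a color-symmetric fixed point. Put $x=\E_{\nu_*}|z|^2$. The second moments at depth $n$ decrease in $n$ and are continuous in $(c,\theta,\delta)$, up to $\theta=1/2$. By (A) and compactness, $x$ is uniformly small when $\delta$ is small.

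It remains to exclude small $x>0$. Two messages $u,v$ combine into $b=(u+v+\bar u\bar v)/Z$, with weight $Z=1+2\re u\bar v$. Average over independent rotations of $u$ and $v$ by cube roots of unity. Then
\begin{align*}
Z|b|^2&\ \longrightarrow\ |u|^2+|v|^2-|uv|^2+O\big(|uv|^2(|u|+|v|)\big),\\
Z|b|^4&\ \longrightarrow\ |u|^4+|v|^4+O(|uv|^2).
\end{align*}
Indeed, the left sides are bounded, and they are smooth when $\min(|u|,|v|)\le1/4$. The rotations remove the terms of first order in $u$ or in $v$.

Now add the incoming messages one at a time. A message from a new factor has second moment $O(x^3)$. For $y=\E_{\nu_*}|z|^4$ we get $y\le r\theta^2y+O(x^2)$, so $y=O(x^2)$. Third absolute moments are then $O(x^{3/2})$, and
\[
x=rx-\tfrac12r^2x^2+O(x^{5/2}).
\]
For $r\le1$ and small $x$ this forces $x=0$.
\end{proof}

\subsection{Small fields}

\begin{lemma}\label{small}
$\E|z|^2\to0$.
\end{lemma}
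\begin{proof}
Keep the trial fixed, write $F_{c'}$ for its value at degree $c'$, and put $\cE=\cE(\pi,\pi)\le0$. The derivative $V'(c')$ is the Poisson($c'$) average of the increments $[Z_{d+1}]-[Z_d]$, which are less than $1$. By Lemma~\ref{fixed}, $V'(c)=\cE$. Comparing Poisson weights gives
\begin{equation}\label{compare}
V'(c')-1\le e^{c-c'}(\cE-1)\quad(c'\ge c),\qquad
0\le1-V'(c')\le e^{c-c'}(1-\cE)\quad(c'\le c).
\end{equation}

We claim that $\cE$ is bounded. This is clear if $\theta_0<1/2$. If $\theta_0=1/2$, then (B) and \eqref{MPformula} give $F_{4.02}\ge-\log3$. On the other hand $F_c\le0$, and \eqref{compare} gives $F_{4.02}\le(4.02-c)(0.48\,\cE+1)$. The claim follows. By \eqref{compare} again,
\[
F_{c_1}\le o(1),\qquad c_1:=\theta^{-2}.
\]

Use the same trial in the enlarged model at degree $c_1$. Fix $\delta\in(0,\delta_0]$ with $1-e^{-4\delta}>3\delta$, and put $\cE_4=[Z_4]$. The interpolation bound still applies. Indeed, the expansion of a new factor contains only fourth powers of real multi-overlaps, with negative coefficients, so its remainder has the sign of $-(x^4-4xy^3+3y^4)$.

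The first new factor at the site contributes $\cE_4+o(1)$, by Lemma~\ref{fixed} and $c-c_1\to0$. Each further one contributes at most $0$, by Jensen's inequality over its $g_j$. Lemma~\ref{liquid} therefore yields
\[
0\le F_{c_1}+(1-e^{-4\delta})(\cE_4+o(1))-3\delta\,\cE_4 .
\]
Let $q_j=\E|\E(z\mid\omega_0,\dots,\omega_j)|^2$, and let $\alpha\wedge\alpha'$ be the depth at which two samples from $v$ separate. The second-order term of the expansion gives $\cE_4\le-C^{-1}\E\,q_{\alpha\wedge\alpha'}^4$. Hence $\E\,q_{\alpha\wedge\alpha'}\to0$.

It follows that $\E z\to0$. Computing the first two moments also gives $\overline{Z_d}\to1$ in $L^2$ for each $d$. Since $W$ has mean one and $Z_d$ is bounded, $\E|W-(Z_d)_\alpha|\to0$. By Lemma~\ref{fixed}, any weak limit $\nu$ of the law of $z$ has mean zero and satisfies
\[
\int\varphi\,d\nu=\E_\nu\,Z_d\,\varphi(B)
\]
at $(c_0,\theta_0)$, for continuous $\varphi$. This is the reconstruction recursion, so $\nu=\delta_0$ by (A).
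\end{proof}

\subsection{Zero temperature limit}\label{zero}

\begin{lemma}\label{soft}
$\E Y(z)^p\le C_p$ for every $p\ge1$.
\end{lemma}
\begin{proof}
Assign each input to a color at which $f_{z_i}$ is smallest. At the other two colors $f_{z_i}\ge3/4$. Let $y_\sigma$ be the product of $Y(z_i)$ over the inputs assigned to $\sigma$. Then $\prod_if_{z_i}(\sigma)\ge(3/4)^d/y_\sigma$, so
\[
Z_d\ge\frac{(3/4)^d}{3\min_\sigma y_\sigma},\qquad Y(B)\le2^{d+1}\cdot(\text{second largest }y_\sigma).
\]
Let $1\le t\le L$ and $\Pi=\prod_i\min(Y(z_i),L)$. Then $Z_d<2t^{-1/2}$ implies $\Pi\ge C^{-d-1}t^{3/2}$, and $Y(B)>t$ implies $\Pi\ge C^{-d-1}t^2$.

Use Lemma~\ref{fixed} with the density $W$, and separate the event $\overline{Z_d}<t^{-1/2}$. By Markov's inequality over $\alpha$, this event has probability at most $2\Prob(Z_d<2t^{-1/2})$. Thus
\begin{align}
\Prob(Y>t)&\le2\Prob(Z_d<2t^{-1/2})+t^{1/2}\,\E\big[(3/2)^d\,\mathbf 1\{Y(B)>t\}\big]\nonumber\\
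&\le t^{-3p/2}\,\Gamma_p\big(\E\min(Y,L)^p\big),\qquad \Gamma_p(s):=C_p\,\E(C_ps)^d<\infty .\label{tail}
\end{align}
With $s_L=\E\min(Y,L)$, integration gives, for any $R\ge2$,
\[
s_L\le2+R\,\Prob(Y>2)+2R^{-1/2}\Gamma_1(s_L).
\]
Choose $R$ with $2R^{-1/2}\Gamma_1(4)\le1/2$. By Lemma~\ref{small}, eventually $R\,\Prob(Y>2)\le1/2$. Then $s_L\le4$ implies $s_L\le3$. Since $s_L$ is continuous in $L$ and $s_1=1$, we get $\E Y\le3$. Finally, \eqref{tail} turns a bound on the moment of order $p$ into one of order $5p/4$, and we iterate.
\end{proof}

We can now construct minimizers at $\beta=\infty$. Fix $k$ and $c>4$ close to $4$, and take a subsequential limit of minimizers as $\beta\to\infty$. For $\eta>0$ we have
\[
0\le[Z+\eta]-[Z]\le\eta\,\E Z^{-1}.
\]
So Lemma~\ref{soft} shows that $F$ converges along this sequence. For any fixed admissible trial, $F$ also converges as $\beta\to\infty$, by monotone convergence of the unnormalized weights. Hence the limit is a minimizer at $\beta=\infty$.

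The bounds of Lemmas~\ref{small} and \ref{soft} are uniform in $\beta$ and pass to the limit. They survive reduction because $|z|^2$ and $Y$ are convex. Lemma~\ref{fixed} then applies. From now on we allow $\beta=\infty$, with these minimizers.

\subsection{Fluctuations in the last level}

\begin{lemma}\label{moments}
For every integer $p\ge3$, $\E|\xi|^p\le C_p\Delta^{p/2}$ if $k\ge1$, and $\E|z|^p\le C_p(\E|z|^2)^{p/2}$ if $k=0$.
\end{lemma}
\begin{proof}
If $k\ge1$, obtain $z'$ from $z$ by resampling $\omega_k$. If $k=0$, put $z'=0$. It suffices to prove $M_p\le C_pM_2^{p/2}$ for $M_p=\E|z-z'|^p$. By Lemma~\ref{fixed},
\[
M_p=\E\,\widetilde W|B-B'|^p,\qquad \widetilde W=W\,(Z_d')^{m_k}/\E_kZ_d^{m_k},
\]
with $\widetilde W=1$ if $k=0$.

Changing one input at a time gives $|B-B'|\le\sum_iL_i|z_i-z_i'|$. Here $L_i$ is the Lipschitz constant of $B$ in its $i$-th argument over all of $D$. It does not depend on input $i$, it tends to $\theta$ in probability, and
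\[
L_i\le C^d\prod_{j\ne i}\big(Y(z_j)+Y(z_j')\big)^2 .
\]
Moreover, $Z_d$ lies between the minimum and the maximum over $\sigma$ of $\prod_{j\ne i}f_{z_j}(\sigma)$. Hence $\widetilde W\le W_i$, where $W_i$ does not depend on input $i$ and tends to $1$ in probability. By Lemma~\ref{soft}, each moment of $W_i$ is at most $C^d$.

Now use $(\sum_ix_i)^p\le\sum_ix_i^p+C_pd^p\sum_{i\ne j}x_i^{p-1}x_j$. Independence and H\"older's inequality give
\[
M_p\le(c\theta^p+o(1))\,M_p+C_pM_p^{1-1/p}M_2^{1/2}.
\]
Since $c\theta^p\le1/2+o(1)$, the lemma follows.
\end{proof}

For a message with $\E|z|^2=x$ and $\E z^2=\zeta$, define the kernel
\[
\kappa(\sigma,\sigma')=\E\,(2\re z\bar\sigma)(2\re z\bar\sigma')=2\re(x\sigma\bar\sigma'+\zeta\bar\sigma\bar\sigma').
\]
We denote it by the pair $(x,\zeta)$. Let $\kappa\circ\kappa$ be its square as an operator. Let $\kappa*\kappa$ be the part of its pointwise square which has mean zero in each variable. Using $\sigma^2=\bar\sigma$ one finds
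\begin{equation}\label{kernels}
\kappa\circ\kappa=(x^2+|\zeta|^2,\,2x\zeta),\qquad \kappa*\kappa=(x^2,\,\bar\zeta^{\,2}),\qquad
\av{\kappa\kappa'}=2(xx'+\re\zeta\bar\zeta').
\end{equation}

\begin{lemma}\label{RS}
$\Phi_1\le\ann-(\frac1{12}-o(1))(r-1)^3$ and $\Phi_0\ge\ann-(\frac2{27}+o(1))(r-1)^3$. In particular $\Phi_1<\Phi_0$.
\end{lemma}
\begin{proof}
Take a minimizer with $k=0$, and put $\mu=\E z$. An input equal to $0$ acts as an absent input. So the $j$-th derivative in $c$ of a Poisson average is the mean of a $j$-fold difference between $z_i$ and $0$, for $i\le j$. By Taylor's formula and Lemmas~\ref{soft} and \ref{moments}, it is $O((|\mu|+x)^j)$. Applied to $B$, this gives $\mu=c\lambda\mu+O((|\mu|+x)^2)$, so $\mu=O(x^2)$. Applied to $V$, it leaves only the terms with two and three inputs, up to $O(x^4)$.

For integer $m$, the part of $\E Z_3^m$ which is quadratic in each input is $\lambda^6\av{A^3}$, where $A=\sum_{a<b\le m}\kappa(\sigma^a,\sigma^b)$. We have
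\[
\av{A^3}=\tbinom m2\big\langle\kappa\,\big(\kappa*\kappa+2(m-2)\,\kappa\circ\kappa\big)\big\rangle .
\]
Both sides are polynomials in $m$, so the identity extends to all $m$. By \eqref{kernels}, the contribution of second moments to $F$ through third order is
\begin{equation}\label{cubic}
(m-1)\Big\{\frac{r^2-r}2(x^2+|\zeta|^2)+\frac{r^3}6\big(x^3+\re\zeta^3+2(m-2)(x^3+3x|\zeta|^2)\big)\Big\}.
\end{equation}

For $k=0$ we set $m=0$. The only other terms that are not $O(x^{7/2})$ are positive multiples of $\E(\re z\bar z')^3\ge0$. They come from two inputs and from the edge. With $y^2=x^2+|\zeta|^2$ and $|\zeta|\le x$, we have $3x^3+12x|\zeta|^2-\re\zeta^3\ge3y^3$. Therefore
\[
F\ge-\tfrac12(r^2-r)y^2+(\tfrac12-o(1))y^3\ge-(\tfrac2{27}+o(1))(r-1)^3 .
\]

For $k=1$, take $m_1=1/2$ and let $z(\omega_1)$ be uniform on the circle $|z|^2=r-1$. Then \eqref{cubic} holds up to $O((r-1)^4)$ and gives $F=-(r-1)^3/12+O((r-1)^4)$.
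\end{proof}

\section{Instability of the last step}

By Lemma~\ref{RS}, a minimizer with at least one step cannot reduce to depth $0$. So we now assume $k\ge1$, and write $m=m_k$ and $\zeta=\E\xi^2/\Delta$.

\subsection{Splitting a level}

Replace the last level by two levels, with parameters $m'$ and then $m$. There are two trivial ways to do this. In $\pi^1$ the variable $\omega_k$ is revealed at the first of the two levels, and in $\pi^0$ at the second. When $m'=m$, both are fixed points of the corresponding recursion $\cT_m$. Fix $\ell\ge1$ and define
\[
\pi_t=\cT_m^{\,\ell}\big((1-t)\pi^0+t\pi^1\big),\qquad
J(t)=\partial_{m'}F(\pi_t)\big|_{m'=m},\qquad 0\le t\le1 .
\]
In words, we grow a Poisson tree of depth $\ell$ and mark each vertex of generation $\ell$ (a \emph{leaf}) with probability $t$. The marked leaves reveal $\omega_k$ early.

Merging the two levels of $\pi_t$ gives back $\pi$. Hence $F(\pi_t)=F(\pi)$ at $m'=m$. If $J(t)>0$ for some $t$, then lowering $m'$ slightly gives a better trial with $k+1$ steps.

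\begin{lemma}\label{ends}
$J(0)=J(1)=J'(0)=J'(1)=0$.
\end{lemma}
\begin{proof}
The value $F(\pi^0)$ does not depend on $m'$, so $J(0)=0$. Also $J(1)=\partial_{m_k}F(\pi)=0$, because $m_{k-1}<m_k<1$.

By \eqref{variation}, $\partial_tF(\pi_t)=c\,\cE_{m'}(\dot\pi_t,\cT_{m'}\pi_t-\pi_t)$, where the subscripts show the dependence on $m'$. The form $\cE_m$ depends only on merged laws, and the merged image of $\dot\pi_t$ is zero. So $\cE_m(\dot\pi_t,\cdot)=0$. Dividing by $m'-m$ and letting $m'\to m$ gives
\[
J'(t)=c\,\partial_{m'}\cE_{m'}(\dot\pi_t,\cT_m\pi_t-\pi_t)\big|_{m'=m}.
\]
This vanishes at $t=0$ and $t=1$. Lemma~\ref{soft} justifies the differentiations.
\end{proof}

We now need only the leading order of the third and fourth derivatives of $J$.

\begin{lemma}\label{derivatives}
For fixed $\ell$ and $j=3,4$, uniformly in $t\in[0,1]$,
\[
J^{(j)}(t)=j!\,\big(b_j(\zeta,m)+o(1)\big)\Delta^j .
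\]
Here $b_j$ is a polynomial in $(\zeta,\bar\zeta,m)$ whose coefficients depend only on $\theta_0$ and $\ell$.
\end{lemma}
\begin{proof}
The site term of $J$ lives on a tree $G$ consisting of a root and its Poisson($c$) branches of depth $\ell$. The edge term lives on two such branches joined by an edge. Note that $\E\,C^{|G|}<\infty$ for every $C$.

Let $Z$ be the normalized partition function of $G$, with the inputs at its leaves. Let $Z'$ be the product of the partition functions of its branches. Both lie between $\prod_vY(z_v)^{-1}$ and $C^{|G|}$.

Successive tilts compose. Hence each term of $J$ has the form $\E\,Wh_S$, where $W$ is the density of the tilt by $Z$ and $S$ is the set of marked leaves. Given the earlier levels, $m^2h_S$ is the relative entropy between two laws of the marked variables $\omega_k$: their law under the weight $Z^m$, and their law under the weight $Z'^m$.

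This expression is regular as $m\to0$. Write $\E_{S^c}$ for the integral over the unmarked $\omega_k$, and put
\[
U=\frac1m\log\frac{\E_{S^c}Z^m}{\E_{S^c}Z'^m}=\int_0^1\E^{(a)}\log\frac Z{Z'}\,da,\qquad\text{so that}\qquad
h_S=\int_0^1a\operatorname{Var}^{(a)}(U)\,da .
\]
Here $\E^{(a)}$ is taken over the unmarked variables with weight $Z^{am}Z'^{(1-a)m}$. The variance is taken over the marked ones with weight $e^{amU}\E_{S^c}Z'^m$.

The $j$-th derivative in $t$ is a sum over ordered $j$-tuples of distinct leaves. Each summand is the $j$-fold difference, marked minus unmarked, of $h_S$. At these $j$ leaves replace $z_i$ by $\E_kz_i+s_i\xi_i$, and call the difference $g(s_1,\dots,s_j)$. At $s_i=0$ both $g$ and $\partial_{s_i}g$ vanish, the latter because $\E_k\xi_i=0$. Thus
\[
g(1,\dots,1)=\int_{[0,1]^j}\prod_i(1-s_i)\;\partial_{s_1}^2\cdots\partial_{s_j}^2g\;ds .
\]

The integrand is a finite sum of conditional expectations. Each contains exactly two factors $\xi_i$ for every $i$, possibly from conditionally independent copies. These are multiplied by a coefficient built from the normalized weights above and from $\log Z$, $\log Z'$ and their derivatives.

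Since $Y$ is convex, Lemma~\ref{soft} bounds each moment of these coefficients, and of $W$, by $C^{|G|}$. By Lemma~\ref{small}, they converge in probability to their values when all messages are zero, uniformly in $s$, $m$ and the marks. By Lemma~\ref{moments}, $\xi_i/\sqrt\Delta$ is bounded in every $L^p$. H\"older's inequality therefore lets us replace the coefficients by their values at zero, and $W$ by $1$, with an error $o(\Delta^j)$ after summing over trees and leaves.

What remains is multilinear in the conditional covariance matrices of the $\xi_i$, polynomial in $m$, and independent of the other marks. The leaves are independent, so averaging replaces each covariance by the kernel $\Delta\cdot(1,\zeta)$. The coefficients are continuous in $(c,\theta)$, and we may evaluate them at $(c_0,\theta_0)$.
\end{proof}

\subsection{The fourth-order coefficient}

We compute $b_3$ and $b_4$ at $c\lambda^2=1$. They are polynomials in $m$, so we may take $m$ to be a positive integer. The replicas below only serve to identify these polynomials.

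The weight $Z^m$ is then the partition function of $m$ replicas. A marked leaf acts through $\prod_{a\le m}(1+2\re z\bar\sigma^a)$, and an unmarked leaf through the mean of this product. To first order in the covariance of each leaf, their difference is unchanged if we replace them by
\[
1+2\re\Big(z\sum_{a\le m}\bar\sigma^a\Big)\qquad\text{and}\qquad1 .
\]
Take $z$ centered and symmetric under $z\to-z$, with kernel $\varepsilon\kappa$, where $\kappa=(1,\zeta)$. Put $u=t\varepsilon$. Then $b_j$ is the coefficient of $u^j$ in $J$, after dropping the terms with more powers of $\varepsilon$ than of $t$.

The relative entropies are now of the form $\E\Lambda(Z)=\partial_n\E Z^n|_{n=1}$. So we take $n$ blocks of $m$ replicas. Call two replicas \emph{adjacent} if they lie in different blocks, and set
\[
A=\sum_{\{a,b\}\text{ adjacent}}\kappa(\sigma^a,\sigma^b).
\]
Let $\rho_i$ be the mean of the $n$-th tensor power of the normalized message at height $i$. Thus $\rho_0=1+uA$. The \emph{weight} of a Fourier character is the number of replicas on which it depends. The edge operator $K$ multiplies the component of weight $w$ by $\lambda^w$. Averaging over the degree, with $\chi=cK(\rho_\ell-1)$, gives
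\begin{equation}\label{landau}
m^2J=\partial_n\Big\{\av{e^\chi}-\tfrac12\av{\chi\,(cK)^{-1}\chi}\Big\}_{n=1}.
\end{equation}

Similarly, $\rho_{i+1}$ is obtained from $\exp(cK(\rho_i-1))$ by setting $n=1$ in each Fourier coefficient. Indeed, a coefficient of the exponential is a moment of the normalized message under the weight $Z^n$, while the recursion uses the weight $Z$.

Decompose $A^2=\sum_{w=0}^4A_w$ by weight. The coefficients of $A_0$, of $A_1$, and of the part of $A_2$ inside a block all contain the factor $n-1$. On an adjacent pair, $A_2$ has kernel $\kappa*\kappa+2(n-2)m\,\kappa\circ\kappa$. The coefficients of $A_3$ and $A_4$ do not depend on $n$. Put
\[
a_w=\lambda^{w-2},\qquad L_w=a_w+a_w^2+\dots+a_w^\ell,\qquad \gamma_w=m^{-2}\partial_n\av{A_w^2}\big|_{n=1}.
\]
The recursion then gives
\[
\chi=uA+\frac{u^2}2\sum_{w=2}^4L_wA_w+O(u^3),
\]
with $n=1$ in the coefficients of $A_2$. We insert this into \eqref{landau}. The $O(u^3)$ term does not contribute at fourth order, because $cKA=A$. Using \eqref{kernels} we obtain
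\begin{align}
b_3&=\tfrac16\big(1+\re\zeta^3-2m(1+3|\zeta|^2)\big),\label{b3}\\
b_4&=\sum_{w=2}^4\gamma_w\Big(\frac1{24}+\frac{L_w}4+\Big(1-\frac1{a_w}\Big)\frac{L_w^2}8\Big),\label{b4}\\
\gamma_2&=\big(1-2m(1+|\zeta|^2)\big)^2+|\bar\zeta^{\,2}-4m\zeta|^2 .\nonumber
\end{align}

\begin{lemma}\label{positive}
If $4\le c_0<126+16\sqrt{62}$, there is an $\ell$ such that $b_4>0$ on the whole set $\{|\zeta|\le1,\ 0\le m\le1\}$.
\end{lemma}
\begin{proof}
Write $\theta=\theta_0$. The term $w=2$ in \eqref{b4} equals $(1/24+\ell/4)\gamma_2\ge0$. As $\ell\to\infty$, the other two terms converge uniformly to
\[
b_\infty=\frac{\gamma_3+\gamma_4}{24}-\frac{\gamma_3}8\,\frac\theta{1+\theta}+\frac{\gamma_4}8\,\frac{\theta^2}{1-\theta^2}.
\]
By compactness, it suffices to show $b_\infty>0$ at the zeros of $\gamma_2$. One zero is $\zeta=0$, $m=1/2$. At any other zero $|\zeta|=4m$ and $2m+32m^3=1$, so $m=1/4$ and $\zeta^3=1$.

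We need three counts in the adjacency graph. This graph has $nm$ vertices of degree $\nu=(n-1)m$. Its eigenvalues are $\nu$, $-m$ (with multiplicity $n-1$) and $0$.
\begin{itemize}
\item The sum over triples of the squared number of two-edge paths on the triple is
\[
N_0=9\tbinom n3m^3+n(n-1)m\tbinom m2 .
\]
\item The number of ordered pairs of disjoint directed edges is
\[
N_1=nm\nu\,(nm\nu-4\nu+2).
\]
\item The number of closed walks through four distinct vertices is
\[
N_2=\nu^4+(n-1)m^4-2nm\nu^2+nm\nu .
\]
\end{itemize}
Applying $m^{-2}\partial_n$ at $n=1$ to these counts gives $-(m+\frac12)$, $2$ and $1+m^2$, respectively.

\emph{The case $\zeta=0$, $m=1/2$.} Here $A$ is the sum of $\sigma^a\bar\sigma^b$ over ordered adjacent pairs. In $A_3$, the character $\sigma^a\sigma^b\sigma^c$ and its conjugate each have as coefficient twice the number of paths on the triple. In $A_4$, the character $\sigma^a\sigma^b\bar\sigma^c\bar\sigma^d$ has as coefficient twice the number of matchings of $\{a,b\}$ with $\{c,d\}$. Hence $\av{A_3^2}=8N_0$ and $\av{A_4^2}=2N_1+2N_2$. This gives $\gamma_3=-8$, $\gamma_4=13/2$, and
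\begin{equation}\label{key}
b_\infty=-\frac1{16}+\frac\theta{1+\theta}+\frac{13}{16}\,\frac{\theta^2}{1-\theta^2}
=\frac{16\theta-2\theta^2-1}{16(1-\theta^2)} .
\end{equation}
For $\theta\le1/2$ this is positive exactly when $1/\theta<8+\sqrt{62}$, that is, when $c_0<126+16\sqrt{62}$.

\emph{The case $\zeta^3=1$, $m=1/4$.} After rotating the colors, $\kappa=2\phi(\sigma)\phi(\sigma')$ with $\phi=\sqrt2\re\sigma$, and $\phi^2=1+\phi/\sqrt2$. In $A_3$, a product of three $\phi$'s has coefficient $4\sqrt2$ times the number of paths on the triple. In $A_4$, a product of four $\phi$'s has coefficient $8$ times the number of perfect matchings of the four replicas. Hence $\av{A_3^2}=32N_0$ and $\av{A_4^2}=8N_1+16N_2$. This gives $\gamma_3=-24$ and $\gamma_4=33$, and all three terms of $b_\infty$ are positive.
\end{proof}

\section{The phase diagram}

We can now state the result. Recall that $c_*=126+16\sqrt{62}$.

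\begin{theorem}
\textup{(a)} Let $4\le c_0<c_*$. There is a neighborhood of $(c_0,c_0^{-1/2})$ such that, at each of its points $(c,\theta)$ with $\theta\le1/2$ and $c\theta^2>1$,
\[
\Phi_0>\Phi_1>\Phi_2>\cdots .
\]
In particular:
\begin{itemize}
\item For each $4<c<c_*$, there is an interval of temperatures immediately below $T_{\rm local}$ on which $\Phi<\Phi_k$ for every $k$.
\item There is $\varepsilon>0$ with the following property. For $4<c<4+\varepsilon$ and every $k$, there is $\eta>0$ such that, with high probability, $G(N,c/N)$ is 3-colorable and has at most $e^{N(\Phi_k-\eta)}$ proper 3-colorings.
\end{itemize}
\textup{(b)} Let $c_0\ge4$ be arbitrary, and let $(c,\theta)\to(c_0,c_0^{-1/2})$ with $c\theta^2>1$ and $T>0$. Then the last Parisi parameter of any reduced minimizer among color-symmetric $k$-step trials tends to $1/2$, uniformly in $k\ge1$.
\end{theorem}

\begin{proof}
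(a) Lemma~\ref{RS} gives $\Phi_1<\Phi_0$. Suppose that $\Phi_{k+1}=\Phi_k$ along a sequence tending to $(c_0,c_0^{-1/2})$, with arbitrary depths $k\ge1$. Take reduced minimizers, and choose $\ell$ as in Lemma~\ref{positive}. By Lemma~\ref{ends} and the remainder formula for Hermite interpolation, there is $t_*\in(0,1)$ with
\[
J(\tfrac12)=\frac{J^{(4)}(t_*)}{384}=\frac{b_4+o(1)}{16}\,\Delta^4>0 .
\]
Lowering $m'$ then gives a strictly better trial with at most $k+1$ steps, a contradiction.

At positive temperature, $\Phi\le\Phi_{k+1}<\Phi_k$ by \eqref{MPformula}. The number of proper colorings is at most $\mathcal Z_N$ at any finite $\beta$, and $N^{-1}\log\mathcal Z_N$ concentrates. Apply \eqref{MPformula} to a zero-temperature minimizer with $k+1$ steps, and let $\beta\to\infty$. This bounds the number of colorings by $e^{N(\Phi_{k+1}+o(1))}$ with high probability. Colorability is (B).

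(b) By Lemma~\ref{ends} and Rolle's theorem, $J'''$ vanishes somewhere in $(0,1)$. So $b_3\to0$ by Lemma~\ref{derivatives}. Color symmetry gives $\zeta=0$, and \eqref{b3} becomes $b_3=(1-2m)/6$.
\end{proof}

\section{Discussion}

For three colors, the glass phase on Erd\H{o}s--R\'enyi graphs does not begin with a 1RSB phase unless the degree is at least $c_*$. This disproves the expectation of \cite{KZ} that the glass phase is 1RSB at all colorable connectivities. The limit $1/2$ of the Parisi parameter agrees with the fully connected value \cite{GKS}. It differs from the value $1$ read from numerical data on regular graphs in \cite{KZ}.

Equation \eqref{key} explains the contrast with the fully connected model. Its first term, $-1/16$, is the only one that survives at infinite degree, and it is small. The other two terms come from overlaps of three and four replicas, which propagate along the edges of a sparse graph. Both are destabilizing for anti-ferromagnetic interactions. As a check, the same count for $q$ colors at infinite degree, with $m=(q-2)/2$, is proportional to $-(7q^2-24q+12)$. Its root $q\simeq2.82$ is the known stability threshold of the fully connected Potts glass \cite{JK}.

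Several questions remain open. The theorem concerns the variational values $\Phi_k$, and we have not determined the overlap distribution of the finite system. We have no estimate of the width of the region, so 1RSB may be restored deeper in the glass phase, for example near the colorability threshold. For $c_0>c_*$ the coefficient \eqref{key} is negative. This suggests a 1RSB phase, but we have not proved it. On $c$-regular graphs the analogous coefficient is proportional to $16\theta-\theta^2-1$, with $\theta=(c-1)^{-1/2}$. This predicts the same instability for $6\le c\le254$, but our proof covers only the Erd\H{o}s--R\'enyi ensemble. Our results do not bear on the claims of \cite{KZ} for four or more colors.

\end{document}
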